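\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\oS}{\overline{S}}
\newcommand{\oN}{\overline{N}}
\newcommand{\oM}{\overline{M}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\one}{\mathbf{1}}

\title{Complete hyper-K\"ahler metrics on Hilbert schemes of Tian--Yau surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct complete hyper-K\"ahler metrics on the Hilbert schemes of points of the $\mathrm{ALH}^*$ and $\mathrm{ALH}$ gravitational instantons of Tian and Yau. On the Hilbert scheme of $k$ points the volume growth is $r^{4k/3}$ or $r^k$ respectively, and the holonomy is $\mathrm{Sp}(k)$ whenever the compactified surface contains a $(-1)$-curve. More generally, we construct complete Ricci-flat K\"ahler metrics on crepant resolutions of finite quotients of powers of a Tian--Yau space of any dimension. The singular sets extend to infinity, and no model for their resolution is needed. We solve the Monge--Amp\`ere equation on a compactification, compare the solution with the orbifold metric by means of a plurisubharmonic envelope, and carry this comparison from the largest scale down to a fixed one.
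\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

Tian and Yau \cite{TY} found complete Ricci-flat K\"ahler metrics on the complement of a smooth anti-canonical divisor, both when the ambient manifold is Fano and when the divisor is a fiber of a map to a curve. In the form given to it by Hein \cite{Hein}, their method has two steps. One writes down a complete metric of controlled geometry that solves the equation up to an error decaying faster than quadratically, and one then removes the error. This has been carried out for weak Fano manifolds \cite{HSVZ}, for general K\"ahler classes \cite{Chen}, for asymptotically cylindrical manifolds \cite{HHN}, and for divisors with two proportional components \cite{CL}. By a different argument, Li and Liu \cite{LL} have treated normal crossing divisors in Fano $n$-folds with fewer than $n$ components, all ample.

Song \cite{Song} considered threefolds with an anti-canonical K3 divisor whose normal bundle is only nef and big. The model at infinity is then a crepant resolution of a Ricci-flat orbifold whose singular curves are noncompact, and the first step requires a family of ALE gluings with uniform estimates. Behind this lies a general question. Does a crepant resolution of a complete Ricci-flat K\"ahler orbifold carry a complete Ricci-flat metric when the singular set extends to infinity?

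The best known instance is the Hilbert scheme $S^{[k]}$ of $k$ points on a hyper-K\"ahler surface $S$, which resolves $S^k/\mathfrak S_k$. For a K3 surface, Beauville \cite{Bea} deduced from Yau's theorem \cite{Yau} that $S^{[k]}$ is hyper-K\"ahler. The noncompact analogues of K3 surfaces are the gravitational instantons, which fall into the types ALE, ALF, ALG, $\mathrm{ALG}^*$, ALH and $\mathrm{ALH}^*$ \cite{SZ}. For ALE surfaces the Hilbert schemes are quiver varieties \cite{Nak}, and their metrics have also been studied analytically by Joyce \cite{Joy} and Carron \cite{Car}. Bow varieties \cite{Che} play a similar role for ALF surfaces. For surfaces that are moduli spaces of Higgs bundles, Boalch \cite{Boa} conjectured that the Hilbert schemes are again such moduli spaces, and Groechenig \cite{Gro} proved this for five families. For the two most collapsed types, $\mathrm{ALH}^*$ and ALH, we know of no construction of a complete hyper-K\"ahler metric on $S^{[k]}$. These are the types produced by Tian and Yau; see \cite{HSVZ,CC} for their compactifications.

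In this paper we settle these two cases. Let $\oS$ be a weak del Pezzo surface with a smooth anti-canonical curve $D_S$, or a rational elliptic surface with a smooth fiber $D_S$, and let $S=\oS\setminus D_S$. A K\"ahler form $\kappa_S$ on $\oS$ induces a class $[\kappa_0]$ on $\oS^{[k]}$. If $E_0$ denotes the exceptional divisor of the Hilbert--Chow morphism, then $[\kappa_0]-b[E_0]$ is a K\"ahler class for all small $b>0$. A holomorphic two-form on $S$ with a simple pole along $D_S$ induces a holomorphic symplectic form $\sigma$ on $S^{[k]}$ \cite{Bea}.

\begin{theorem}\label{main}
Let $k\geq2$, and suppose that $[\kappa_0]-b[E_0]$ is a K\"ahler class on $\oS^{[k]}$. Its restriction to $S^{[k]}$ contains a complete hyper-K\"ahler metric with holomorphic symplectic form $\sigma$. Balls of large radius $r$ about a fixed point have volume comparable to $r^{4k/3}$ in the weak del Pezzo case, and to $r^k$ in the rational elliptic case. If $\oS$ contains a $(-1)$-curve, the holonomy group is $\mathrm{Sp}(k)$.
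\end{theorem}

When $\oS$ is a del Pezzo surface every $b>0$ occurs, because adding multiples of $[D_S]$ to $[\kappa_S]$ does not change its restriction to $S$. In this case $\oS^{[k]}$ is weak Fano, like the threefolds in \cite{Song}. However, the anti-canonical divisor at infinity is now singular, with up to $k$ branches through a point, and the contracted locus has strata of arbitrary depth.

Theorem \ref{main} follows from a more general result. We recall Tian--Yau spaces $(S,\omega_S)$ of dimension $d\geq2$ in Definition \ref{TYdef}. They are either of Calabi type, where we put $p=1+1/d$, or cylindrical, where $p=2$. In both cases $\omega_S=\kappa_S+dd^c\varphi_S$ for a K\"ahler form $\kappa_S$ on the compactification $\oS$. Put $\oN=\oS^k$, $N=S^k$ and $n=dk$. Let $\omega_0$, $\kappa_0$ and $\Omega$ be the product metric on $N$, the product K\"ahler form on $\oN$, and the product holomorphic volume form on $N$. Let $\Gamma$ be a finite group of automorphisms of $(\oS,D_S)$ preserving $\kappa_S$ and $\varphi_S$.

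\begin{definition}
A subgroup $G\subset\Gamma^k\rtimes\mathfrak S_k$ is \emph{admissible} if it preserves $\Omega$ and acts on $\oN$ freely in codimension one. In the cylindrical case, where $\oS$ fibers over $\mathbb P^1$, we also require that $G$ act faithfully on $(\mathbb P^1)^k$.
\end{definition}

Let $\pi\colon\oM\to\oY=\oN/G$ be a projective crepant resolution, and let $M=\pi^{-1}(N/G)$. The volume form $\omega_0^n$ induces a smooth positive volume form $\mu$ on $M$. We write $B_\rho\subset N$ for the product of $k$ copies of the ball of radius $\rho$ about a fixed point of $S$.

\begin{theorem}\label{general}
Let $G$ be admissible, and let $E$ be a $\pi$-exceptional $\mathbb R$-divisor such that $\mathfrak c=\pi^*[\kappa_0]-[E]$ is a K\"ahler class on $\oM$. Then $M$ carries a complete Ricci-flat K\"ahler metric $\omega$ with
\begin{equation}
[\omega]=\mathfrak c|_M,\qquad \omega^n=\mu .
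\end{equation}
Its volume growth is $r^{2k/p}$. It is asymptotic to the orbifold metric in the mean: for some $\delta>0$,
\begin{equation}\label{mean}
\fint_{B_\rho}|\omega-\omega_0|_{\omega_0}\,d\mu\leq C\rho^{-\delta},\qquad\rho\geq1 .
\end{equation}
\end{theorem}

We do not prove pointwise asymptotics, curvature bounds or uniqueness for these metrics.

A gluing proof would need models for all the ways in which points can collide while escaping to a collapsing end. We avoid such models altogether. The only information we use about the resolution is that it changes the volume of a large K\"ahler class by a term of lower order. This implies that the largest potential lying below the orbifold potential, with the prescribed singularity along $E$, coincides with the orbifold potential outside a set of polynomially small density. This envelope serves as our approximate solution. Its error is not small pointwise, but it is small in measure.

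We then solve Monge--Amp\`ere equations on $\oM$ whose solutions have nonnegative Ricci curvature and are almost Ricci-flat on a large region $B_R$. An energy estimate shows that their potentials differ from the model by $O(R^\beta)$ for some $\beta<2$. The main step is to replace $R$ by any smaller scale $\rho$. The difference of potentials is almost subharmonic for the model and almost superharmonic for the unknown metric, and the two metrics are close in $L^1$. The difference is therefore close to a harmonic function on $N$, and such functions decay quadratically toward the center. Completeness of the limit comes from a Harnack inequality on the compact approximations.

Several of these ideas have precedents. Improving an estimate from scale to scale by comparison with the linearized equation is the method of Savin \cite{Sav}. Li and Liu \cite{LL} use a linear limit of rescaled errors across scales to construct complete Calabi--Yau metrics. The energy estimate combines Yau's integration by parts \cite{Yau} with the iteration of De Giorgi and Stampacchia. The contact sets of envelopes were studied by Berman \cite{Ber} and by Ross and Witt Nystr\"om \cite{RWN}. Biquard and Guenancia \cite{BG} obtained Tian--Yau metrics as limits of conical metrics on the compactification. The last step is a noncompact version of the Bochner argument in \cite{Bea}.

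Section \ref{s2} collects the properties of the orbifold model. Section \ref{s3} constructs the reference metric. Section \ref{s4} introduces the compact approximations and estimates them at the outer scale, and Section \ref{s5} carries out the iteration. Section \ref{s6} proves Theorem \ref{general}, and Section \ref{s7} deduces Theorem \ref{main}.

We use the conventions
\begin{equation}
dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial,\qquad \Delta_\omega u=\tr_\omega dd^cu,\qquad \Delta_0=\Delta_{\omega_0}.
\end{equation}
Constants $c,C>0$ depend only on the fixed data, and $A\asymp B$ means $cA\leq B\leq CA$. Products of positive currents with continuous potentials are those of Bedford and Taylor \cite{BT}. They do not charge proper analytic subsets, and integration by parts and the comparison principle hold for them.

\section{The orbifold model}\label{s2}

This section records what we need to know about the product $N$. Only rough information on the Tian--Yau metric is used, namely its quasi-isometry class and the leading term of its potential. From this we derive an iteration lemma and a decay estimate for harmonic functions. The latter is the linear input for Section \ref{s5}.

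\subsection{Tian--Yau spaces}

Let $\oS$ be a projective manifold of dimension $d\geq2$, let $D_S\in|-K_{\oS}|$ be smooth and connected, and let $S=\oS\setminus D_S$. We assume one of the following.
\begin{enumerate}
\item[(A)] The normal bundle of $D_S$ is ample. We put $p=1+1/d$.
\item[(B)] $D_S$ is a fiber of a morphism $\oS\to\mathbb P^1$. We put $p=2$.
\end{enumerate}
In both cases $|lD_S|$ is base-point-free for some large $l$. A basis of the functions with poles of order at most $l$ along $D_S$ gives a map $F\colon S\to\mathbb C^J$. We take it orthonormal for a $\Gamma$-invariant inner product and set
\begin{equation}
\tau_S=1+\frac1l\log(1+|F|^2),\qquad\alpha_S=dd^c\tau_S .
\end{equation}
Then $\alpha_S$ extends to a smooth semipositive form in $c_1(D_S)$, which is positive near $D_S$ in case (A).

Let $\kappa_S$ be a K\"ahler form on $\oS$, and let $\mu_S$ be the volume form of a holomorphic $d$-form with a simple pole along $D_S$. We have $\mu_S(\{\tau_S\leq T\})=mT+O(1)$ for some $m>0$, while $\int(\kappa_S+t\alpha_S)^d$ is a polynomial in $t$ of degree $1/(p-1)$. Hence there is a unique function $f(T)=c_ST^p$ such that
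\begin{equation}\label{normal}
\int_{\oS}(\kappa_S+f'(T)\alpha_S)^d=\bigl(1+O(T^{1-p})\bigr)\,\mu_S(\{\tau_S\leq T\}).
\end{equation}

\begin{definition}\label{TYdef}
A \emph{Tian--Yau space} is such a manifold $S$ with a K\"ahler metric $\omega_S=\kappa_S+dd^c\varphi_S$ such that $\omega_S^d=\mu_S$ and
\begin{equation}\label{TYeq}
\varphi_S=f(\tau_S)+O(\tau_S),\qquad\omega_S\asymp\kappa_S+dd^cf(\tau_S).
\end{equation}
It is of \emph{Calabi type} in case (A) and \emph{cylindrical} in case (B).
\end{definition}

In case (A) such a metric exists whenever $[\kappa_S|_{D_S}]$ is proportional to the first Chern class of the normal bundle \cite{TY,HSVZ}. This condition is automatic when $d=2$. In case (B) it exists for every $\kappa_S$ \cite{TY,Hein,HHN}. The metrics constructed there are asymptotic to the Calabi model or to a cylinder, and their potentials differ from the model potential by bounded functions. The term $O(\tau_S)$ in \eqref{TYeq} absorbs the choices of background form and of Hermitian metric on $\mathcal O(D_S)$.

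Fix a point $o\in S$.

\begin{lemma}\label{geom}
On a Tian--Yau space the following hold for large $T$.
\begin{enumerate}
\item $|d\tau_S^{p/2}|+|dd^c\tau_S^p|\leq C$, and $\tau_S^{p/2}\asymp1+\dist(o,\cdot)$.
\item The level set $\{\tau_S=T\}$ has diameter at most $CT^{(p-1)/2}$.
\item If $R=\dist(o,\{\tau_S=T\})$, then $\{\tau_S\leq T-CT^{1/2}\}\subset B(o,R)\subset\{\tau_S<T\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{TYeq}, $\omega_S\asymp\kappa_S+\tau_S^{p-1}\alpha_S+\tau_S^{p-2}d\tau_S\wedge d^c\tau_S$. This gives the derivative bounds and the lower bound on the distance. Radial curves in a tubular neighborhood of $D_S$ give the upper bound. The level set is a circle bundle over $D_S$ whose metric is at most $CT^{p-1}$ times a fixed one, which gives (2).

Let $T'\leq T-C'T^{1/2}$ be large. By (1), a shortest geodesic from $o$ to $\{\tau_S=T\}$ meets $\{\tau_S=T'\}$ at distance at most $R-cC'T^{(p-1)/2}$ from $o$. If $C'$ is large, (2) shows that this whole level set lies in $B(o,R)$. The remaining points form a fixed compact set.
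\end{proof}

\subsection{Analysis on the product}

On $N$ we write $\mu=\omega_0^n$, $\tau_i=\tau_S(x_i)$, $\varphi_0=\sum_i\varphi_S(x_i)$ and $\alpha_0=\sum_idd^c\tau_i$. Put
\begin{equation}
N_T=\{\max_i\tau_i\leq T\},\qquad B_\rho=B(o,\rho)^k .
\end{equation}
For large $T$ and $\rho$ we have $\mu(N_T)=c_NT^k+O(T^{k-1})$ and $\mu(B_\rho)\asymp\rho^{2k/p}$. Composing $\rho^{-2}\sum_i\tau_i^p$ with a fixed function, we obtain from Lemma \ref{geom} a constant $K\geq4$ and smooth $G$-invariant functions $\zeta_\rho\colon N\to[0,1]$, for $\rho\geq1$, such that
\begin{equation}\label{cut}
\zeta_\rho=0\text{ on }B_\rho,\qquad\zeta_\rho=1\text{ outside }B_{K\rho/2},\qquad|dd^c\zeta_\rho|_{\omega_0}\leq C\rho^{-2}.
\end{equation}

We use the following standard inequalities \cite{SC}. On a complete K\"ahler manifold with $\Ric\geq0$, for a constant $A\geq0$ and with $C$ depending only on the dimension,
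\begin{align}
\sup_{B(x,r)}u&\leq C\Bigl(\fint_{B(x,2r)}u_++Ar^2\Bigr)&&\text{if }\Delta u\geq-A\text{ on }B(x,2r),\label{MV}\\
\fint_{B(x,2r)}u&\leq C\Bigl(\inf_{B(x,2r)}u+Ar^2\Bigr)&&\text{if }u\geq0,\ \Delta u\leq A\text{ on }B(x,8r).\label{WH}
\end{align}
The case $A>0$ reduces to the case $A=0$ by taking the product with $\mathbb R$ and adding a multiple of the squared coordinate. The sets $B_\rho$ are the balls of the length metric $\max_i\dist(x_i,y_i)$, which is equivalent to the Riemannian distance. So \eqref{MV} and \eqref{WH} hold for them as well, and so does the Sobolev--Poincar\'e inequality \cite{HK}. In particular, if $u\in W^{1,2}(B_\rho)$ vanishes on at least half of $B_\rho$, then
\begin{equation}\label{Sob}
\Bigl(\fint_{B_\rho}|u|^q\,d\mu\Bigr)^{2/q}\leq C\rho^2\fint_{B_\rho}|du|_{\omega_0}^2\,d\mu,\qquad q=\frac{2n}{n-1}.
\end{equation}

\begin{lemma}\label{DG}
Let $u\in W^{1,2}(B_\rho)$ satisfy $\mu(\{u>0\})\leq\delta\mu(B_\rho)$ with $\delta\leq1/2$. Suppose that for some bounded function $H\geq0$,
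\begin{equation}
\int_{B_\rho}|d(u-L)_+|_{\omega_0}^2\,d\mu\leq\int_{B_\rho}H\,(u-L)_+\,d\mu\qquad\text{for all }L\geq0 .
\end{equation}
Then $u\leq C\delta^{1/2n}\rho^2\bigl(\fint_{B_\rho}H^{2n}d\mu\bigr)^{1/2n}$ almost everywhere.
\end{lemma}

\begin{proof}
Normalize the measure of $B_\rho$ to be one. Put $\Lambda=\rho^2\|H\|_{2n}$ and $y(L)=\int(u-L)_+$, so that $-y'(L)$ is the measure of $\{u>L\}$. By \eqref{Sob} and H\"older's inequality, $\|(u-L)_+\|_q\leq C\Lambda(-y')^{1/2}$. Therefore $y\leq C\Lambda(-y')^{1+1/2n}$, and in particular $y(0)\leq C\Lambda\delta^{1+1/2n}$. Integrating this differential inequality shows that $y$ vanishes at $L=C\Lambda\delta^{1/2n}$.
\end{proof}

Applying the lemma on a ball larger by a fixed factor, we see that for open $U\subset B_\rho$ and $\rho\geq1$,
\begin{equation}\label{tors}
g\in W_0^{1,2}(U),\quad|\Delta_0g|\leq1\quad\Longrightarrow\quad|g|\leq C\rho^2 .
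\end{equation}
The same holds on $S$, which is the case $k=1$.

\begin{proposition}\label{harm}
There is a constant $C$ with the following property. For every small $\theta>0$, if $\rho$ is large in terms of $\theta$ and $h$ is harmonic on $B_\rho$ with $|h|\leq1$, then $\osc_{B_{\theta\rho}}h\leq C\theta^2$.
\end{proposition}

\begin{proof}
The Cheng--Yau estimate \cite{CY} gives $|dh|\leq C\rho^{-1}$ on $B_{\rho/2}$. Integrating the Bochner formula against $1-\zeta_{\rho/K}$ gives $\fint_{B_{\rho/K}}|\nabla^2h|^2\leq C\rho^{-4}$. The Laplacian $\Delta_i$ of the $i$-th factor commutes with $\Delta_0$, so $\Delta_ih$ is harmonic. By \eqref{MV}, $|\Delta_ih|\leq C\rho^{-2}$ on $B_{\rho/2K}$.

Fix all variables but one in $B(o,\theta\rho)$. Choose $T$ with $T^{p/2}\asymp\theta\rho$ and $B(o,\theta\rho)\subset\{\tau_S<T\}$. By Lemma \ref{geom}(2) and the gradient bound, the oscillation of $h$ on $\{\tau_S=T\}$ is at most $C\theta T^{-1/2}$. By \eqref{tors} and the maximum principle, its oscillation on $\{\tau_S\leq T\}$ is at most $C\theta T^{-1/2}+C\theta^2$. For large $\rho$ this is at most $C\theta^2$. We conclude by changing one variable at a time.
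\end{proof}

\section{The reference metric}\label{s3}

We now pass to the resolution. We first find volume forms on $\oM$ with nonnegative Ricci form that approximate $\mu$. We then construct the envelope, and we combine it with a truncation of the orbifold metric to obtain a reference form on $\oM$. The properties used later are collected in Proposition \ref{ref}. From now on we fix
\begin{equation}
\epsilon=\frac{p-1}{4},\qquad\beta=2-\frac{\epsilon}{4n}.
\end{equation}

\subsection{The compactification}

Since $-E$ is $\pi$-ample, the negativity lemma shows that $E$ is effective and that its support is the whole exceptional locus. We denote the support by $E$ as well. Then $M\setminus E$ is the quotient of the locus in $N$ where $G$ acts freely. We identify functions and forms on $M\setminus E$ with $G$-invariant ones on $N$. Integrals over the two spaces differ by the factor $|G|$, which we absorb into the constants. We write $M_T\subset M$ for the set corresponding to $N_T$.

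Smooth invariant closed $(1,1)$-forms, such as $\kappa_0$, $\omega_0$ and $dd^c\zeta_\rho$, have smooth invariant local potentials. They therefore define currents with continuous potentials on the resolution. The non-free locus has zero capacity in $N$. Hence a locally bounded, locally Lipschitz function on $M\setminus E$ whose $\omega_0$-energy is locally finite near $E$ belongs to $W^{1,2}_{\mathrm{loc}}(N)$.

\begin{lemma}\label{lam}
For $T\geq0$ there are smooth plurisubharmonic functions $\lambda_T\geq0$ on $M$ such that $e^{-\lambda_T}\mu$ extends to a smooth positive volume form on $\oM$, and
\begin{equation}
\Bigl|\lambda_T-\sum_i(\tau_i-T)_+\Bigr|\leq C,\qquad\lambda_T\leq Ce^{T'-T}\ \text{ on }M_{T'}\text{ for }T'\leq T .
\end{equation}
As $T\to\infty$, they tend to zero smoothly on compact sets.
\end{lemma}

\begin{proof}
For $x\in N$ consider the polynomial
\begin{equation}
Q_x(\xi)=\prod_{i=1}^k\prod_{g\in\Gamma}\bigl(1+e^{-lT/2}F(gx_i)\cdot\xi\bigr),\qquad\xi\in\mathbb C^J .
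\end{equation}
Let $\|Q_x\|^2$ be the sum of the squared moduli of its coefficients, and put $\lambda_T=\frac{1}{l|\Gamma|}\log\|Q_x\|^2$. The coefficients are $G$-invariant regular functions, and the constant one equals $1$. For polynomials of bounded degree, the norm of a product is comparable to the product of the norms. These facts give the estimates and the convergence.

After multiplication by $\Omega^{-l|\Gamma|}$, the coefficients become invariant sections of $-l|\Gamma|K_{\oN}$ without common zeros. As $\pi$ is crepant, they give sections of $-l|\Gamma|K_{\oM}$ without common zeros. This proves the statement about $e^{-\lambda_T}\mu$.
\end{proof}

Put $\tau=\lambda_0$. Then $\tau-\sum_i\tau_i$ extends continuously to $\oM$, and $\alpha=dd^c\tau$ extends to a smooth semipositive form. The function $e^{-\tau/2}$ is the norm of the section $\Omega^{-1}$ for a smooth metric on $-K_{\oM}$, so it is Lipschitz on $\oM$.

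Choose a K\"ahler form $\kappa\in\mathfrak c$. For some small $a\in(0,1)$, the class $\pi^*[\kappa_0]-(1-a)^{-1}[E]$ also contains a K\"ahler form $\kappa'$. On $\oM\setminus E$ we can write
\begin{equation}
\kappa=\kappa_0+dd^c\gamma,\qquad\kappa'=\kappa_0+dd^c\gamma',\qquad\gamma,\gamma'\leq0 .
\end{equation}
Here $\gamma-\log|s_E|^2$ and $(1-a)\gamma'-\gamma$ extend continuously to $\oM$, where $\log|s_E|^2$ is the corresponding real combination of logarithms of norms of defining sections.

Throughout, $T$ is a large parameter and $t=f'(T)\asymp T^{p-1}$.

\begin{lemma}\label{vol}
Both $\int_{\oM}(\kappa+t\alpha)^n$ and $\int_{\oM}(\kappa'+t\alpha)^n$ equal $(1+O(T^{-\epsilon}))\,\mu(M_T)$.
\end{lemma}

\begin{proof}
By \eqref{normal} this holds for $|G|^{-1}\int_{\oN}(\kappa_0+t\alpha_0)^n$. It is enough to show that the three polynomials in $t$ have the same leading term. In case (A) this term is $t^n\int\alpha^n$. In case (B) the class of $\alpha$ comes from $(\mathbb P^1)^k/G$, and the leading term is a multiple of $t^k$ times the volume of a general fiber. This fiber is disjoint from $E$, because $G$ acts faithfully on the base.
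\end{proof}

\subsection{The envelope}

The function $h_T=\varphi_0-t\tau-\gamma'$ is smooth on $M\setminus E$ and tends to $+\infty$ along the complement of this set in $\oM$. It satisfies $\kappa'+t\alpha+dd^ch_T=\omega_0$. Define
\begin{equation}
P_T=\sup\{u\in\operatorname{PSH}(\oM,\kappa'+t\alpha):u\leq h_T\},\qquad\Psi_T=P_T-h_T\leq0,
\end{equation}
and let $\mathcal C_T=\{\Psi_T=0\}$ be the contact set. It is a compact subset of $M\setminus E$.

The competitors $u$ are uniformly bounded above. So we may replace $h_T$ by a smooth function on $\oM$ without changing $P_T$, altering it only where it exceeds this bound by at least one. The envelope of a smooth function in a K\"ahler class is $C^{1,1}$, and its Monge--Amp\`ere measure is carried by the contact set \cite{Ber,Tos,CZ}. On that set its Hessian agrees with that of the obstacle almost everywhere. Thus
\begin{equation}\label{contact}
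\kappa'+t\alpha+dd^cP_T=\omega_0\ \text{ a.e.\ on }\mathcal C_T,\qquad\mu(\mathcal C_T)=\int_{\oM}(\kappa'+t\alpha)^n .
\end{equation}

\begin{proposition}\label{env}
The sets $\mathcal C_T$ increase with $T$, and
\begin{equation}
\mu(M_T\setminus\mathcal C_T)\leq CT^{k-\epsilon},\qquad P_T+t\tau\geq c\,\tau\min(\tau,T)^{p-1}-C .
\end{equation}
\end{proposition}

\begin{proof}
Let $T'\leq T$ and $t'=f'(T')$. Then $P_{T'}-(t-t')\tau$ is a competitor for $P_T$. So $\Psi_{T'}\leq\Psi_T$, and $\mathcal C_{T'}\subset\mathcal C_T$.

For $0\leq s\leq t$, the function $(s-t)\tau+\inf(\varphi_0-s\tau)$ is also a competitor. Since $\varphi_0\geq c\tau^p-C$, we get
\begin{equation}
P_T+t\tau\geq s\tau-Cs^{p/(p-1)}-C .
\end{equation}
At a given point take $s$ to be a small multiple of $\min(\tau,T)^{p-1}$. This proves the second estimate.

For the first, it suffices by \eqref{contact} and Lemma \ref{vol} to show that $\mathcal C_T\subset M_{T+T^{1-\epsilon}}$. Let $x\in\mathcal C_T$ and suppose that $T''=\tau_S(x_1)>T$. Keeping $x_2,\ldots,x_k$ fixed, consider on $S$ the function
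\begin{equation}
u=\varphi_S-t\tau_S+\Psi_T(\,\cdot\,,x_2,\ldots,x_k).
\end{equation}
It is $(\kappa_S+t\alpha_S)$-plurisubharmonic and bounded above, so it extends to $\oS$. Moreover $u\leq\varphi_S-t\tau_S$, with equality at $x_1$.

Cover $D_S$ by finitely many coordinate charts, and take in one of them the coordinate disc through $x_1$ transverse to $D_S$. The form $\kappa_S+t\alpha_S$ has a potential of size $O(t)$ there. The maximum principle on the part of the disc where $\tau_S>T$ gives $u(x_1)\leq\sup_{\{\tau_S=T\}}u+Ct$. By \eqref{TYeq},
\begin{equation}
f(T'')-f(T)-t(T''-T)\leq CT''.
\end{equation}
At $T''=T+T^{1-\epsilon}$ the left side is at least $cT^{p-2\epsilon}$, and beyond this point its derivative in $T''$ is at least $cT^{p-1-\epsilon}$. Since $p-2\epsilon>1$, the inequality forces $T''<T+T^{1-\epsilon}$ when $T$ is large. The other factors are treated in the same way.
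\end{proof}

\subsection{Closing up the model}

Put $T_j=T-jT^{1-\epsilon}$ for $1\leq j\leq4$, and $R=\dist(o,\{\tau_S=T_1\})$. By Lemma \ref{geom},
\begin{equation}\label{RT}
R\asymp T^{p/2},\qquad N_{T_2}\subset B_R\subset N_{T_1}.
\end{equation}
In particular $T^{-\epsilon}\leq CR^{-\epsilon}$.

On $S$ consider
\begin{equation}
\ell=(t-1)\tau_S+\log(e^{T_1}+e^{\tau_S})+A,
\end{equation}
where $A$ is a constant. The function $\ell-t\tau_S$ is smooth on $\oS$. On $\{\tau_S\geq T_1\}$ it equals $A+O(1)$, and there
\begin{equation}
\kappa_S+dd^c\ell\geq\kappa_S+\tfrac14e^{T_1-\tau_S}d\tau_S\wedge d^c\tau_S .
\end{equation}
Between the levels $T_1$ and $T$, the function $f(\tau_S)-t\tau_S$ drops by at least $cT^{p-2\epsilon}$, which is much larger than the error $O(T)$ in \eqref{TYeq}. So we can choose $A$ such that $\ell<\varphi_S-1$ on $\{\tau_S=T_1\}$ and $\ell>\varphi_S+1$ on $\{\tau_S=T\}$.

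Let $\phi_T$ be $\varphi_S$ on $\{\tau_S\leq T_1\}$, be $\ell$ on $\{\tau_S\geq T\}$, and be a regularized maximum of the two in between. It is smooth and $\Gamma$-invariant. By the concavity of $\det^{1/d}$,
\begin{equation}\label{cap}
(\kappa_S+dd^c\phi_T)^d\geq c\min(1,e^{T_1-\tau_S})\,\mu_S .
\end{equation}
We also have $\phi_T\geq c\,\tau_S\min(\tau_S,T)^{p-1}-C$. Put $\Phi_T=\sum_i\phi_T(x_i)$ and define
\begin{equation}
\hat\varphi_T=a\Phi_T+(1-a)(P_T+t\tau)+\bigl((1-a)\gamma'-\gamma\bigr).
\end{equation}
Then $\hat\varphi_T-t\tau$ is continuous on $\oM$. The reference form is the positive current
\begin{equation}
\hat\omega_T=\kappa+t\alpha+dd^c(\hat\varphi_T-t\tau)=a(\kappa_0+dd^c\Phi_T)+(1-a)(\kappa'+t\alpha+dd^cP_T).
\end{equation}
Let $Z$ be the complement of $\mathcal C_T$.

\begin{proposition}\label{ref}
The following hold, with constants independent of $T$.
\begin{enumerate}
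\item On $N_{T_1}$ we have $\hat\varphi_T+\gamma=\varphi_0+(1-a)\Psi_T$ and $\hat\omega_T\geq a\omega_0$. Moreover $\hat\omega_T=\omega_0$ almost everywhere on $N_{T_1}\setminus Z$.
\item $\mu(Z\cap B_\rho)\leq C\rho^{-\epsilon}\mu(B_\rho)$ for $1\leq\rho\leq R$.
\item $\hat\omega_T^n\geq c\prod_i\min(1,e^{T_1-\tau_i})\,\mu$.
\item $\hat\varphi_T\geq c\,\tau\min(\tau,T)^{p-1}-C$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $N_{T_1}$ we have $\Phi_T=\varphi_0$, so (1) follows from \eqref{contact}. For (2) we may assume that $\rho$ is large. Choose $T'\leq T$ with $T'\asymp\rho^{2/p}$ and $B_\rho\subset N_{T'}$. Then $Z\cap B_\rho\subset N_{T'}\setminus\mathcal C_{T'}$, and Proposition \ref{env} applies. Part (3) follows from \eqref{cap}. Part (4) follows from Proposition \ref{env} and the lower bound for $\phi_T$.
\end{proof}

\section{The compact approximations}\label{s4}

We now solve a Monge--Amp\`ere equation on $\oM$ and compare the solution with the model at the scale $R$. The volume form is cut off slightly before the model is closed up. The reference form is then a subsolution outside $B_R$, so that the estimate uses the geometry of $B_R$ alone.

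By Yau's theorem \cite{Yau} there is a K\"ahler form $\omega_T=\kappa+t\alpha+dd^cu_T$ on $\oM$ with
\begin{equation}\label{eqT}
\omega_T^n=c_T\,e^{-\lambda_{T_3}}\mu,
\end{equation}
where $c_T$ is determined by the total volume. By Lemma \ref{lam}, $\Ric(\omega_T)\geq0$ and the mass of $e^{-\lambda_{T_3}}\mu$ is $(1+O(T^{-\epsilon}))\mu(M_T)$. By Lemma \ref{vol}, $c_T=1+O(R^{-\epsilon})$. Fix $c_0\in(0,1/2)$ such that $B_{2c_0R}\subset N_{T_4}$ for all large $T$. Then
\begin{equation}\label{almost}
\omega_T^n=(1+O(R^{-\epsilon}))\,\mu\qquad\text{on }B_{2c_0R}.
\end{equation}

On $M$ we have $\omega_T=\kappa+dd^c\varphi_T$ with $\varphi_T=t\tau+u_T$. We compare $\varphi_T$ with the model and with the reference by setting
\begin{equation}
w=\varphi_T+\gamma-\varphi_0,\qquad v=\varphi_T-\hat\varphi_T .
\end{equation}
The function $v$ is continuous on $\oM$, and $\omega_T=\hat\omega_T+dd^cv$. The function $w$ tends to $-\infty$ along $E$ and satisfies $\omega_T=\omega_0+dd^cw$ on $M\setminus E$. It is therefore $\omega_0$-plurisubharmonic on $N$. By Proposition \ref{ref}(1), by \eqref{almost}, and by the arithmetic-geometric mean inequality,
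\begin{equation}\label{wv}
w\leq v\text{ on }B_R,\qquad w=v\text{ on }B_R\setminus Z,\qquad\Delta_0w\geq-CR^{-\epsilon}\text{ on }B_{2c_0R}.
\end{equation}
We will bound $w$ from above and $v$ from below.

\begin{proposition}\label{outer}
We have $\sup_{B_{c_0R}}w-\inf_{\oM}v\leq CR^{2-\epsilon/2n}$.
\end{proposition}

\begin{proof}
Outside $N_{T_2}$ some $\tau_i$ exceeds $T_2$. By Lemma \ref{lam} and Proposition \ref{ref}(3), for large $T$ we have there
\begin{equation}
\omega_T^n\leq Ce^{T_3-T_2}\prod_i\min(1,e^{T_1-\tau_i})\,\mu\leq\hat\omega_T^n .
\end{equation}
Inside $N_{T_2}$ we use $\omega_T^n\leq c_T\mu$ and Proposition \ref{ref}(1). Altogether,
\begin{equation}
\omega_T^n-\hat\omega_T^n\leq H\mu,\qquad H=C(R^{-\epsilon}+\one_Z)\one_{N_{T_2}}.
\end{equation}
By Proposition \ref{ref}(2), the averages of $H$ and of $H^{2n}$ over $B_R$ are at most $CR^{-\epsilon}$.

Put $\Theta=\sum_{j=0}^{n-1}\omega_T^j\wedge\hat\omega_T^{n-1-j}$, so that $\omega_T^n-\hat\omega_T^n=dd^cv\wedge\Theta$. For $L\in\mathbb R$ let $v_L=(L-v)_+$. Integration by parts gives
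\begin{equation}\label{energy}
\int_{\oM}dv_L\wedge d^cv_L\wedge\Theta=\int_{\oM}v_L(\omega_T^n-\hat\omega_T^n)\leq\int_{M}v_LH\,d\mu .
\end{equation}
On $N_{T_1}$ we have $\Theta\geq a^{n-1}\omega_0^{n-1}$. By \eqref{RT},
\begin{equation}\label{energy2}
\int_{B_R}|dv_L|^2_{\omega_0}\,d\mu\leq C\int_{B_R}v_LH\,d\mu .
\end{equation}

Let $L_0$ be a median of $v$ on $B_R$. Lemma \ref{DG}, applied to $L_0-v$, gives $v\geq L_1$ on $B_R$, where $L_1=L_0-CR^{2-\epsilon/2n}$. For $L=L_1$ the right side of \eqref{energy} vanishes. Since $\Theta\geq\omega_T^{n-1}$, the function $v_{L_1}$ is constant, and hence zero. So $v\geq L_1$ on all of $\oM$.

Normalize $\inf v=0$, so that $0\leq L_0\leq CR^{2-\epsilon/2n}$. For $L>L_0$, the function $(\min(v,2L)-L)_+$ vanishes on half of $B_R$. By \eqref{energy2} at the level $2L$, its average energy is at most $CLR^{-\epsilon}$. Then \eqref{Sob} gives
\begin{equation}
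\mu(\{v\geq2L\}\cap B_R)\leq C\bigl(R^{2-\epsilon}/L\bigr)^{n/(n-1)}\mu(B_R).
\end{equation}
Integrating in $L$, we find $\fint_{B_R}v\,d\mu\leq CR^{2-\epsilon/2n}$. The proposition follows from \eqref{wv} and \eqref{MV}.
\end{proof}

\section{Decay and iteration}\label{s5}

The estimate of Section \ref{s4} deteriorates as $T\to\infty$, so it does not yet give a limit. In this section we show that it persists at all smaller scales. For $\rho\leq c_0R$ define the excess
\begin{equation}
\mathcal E(\rho)=\sup_{B_\rho}w-\inf_{B_\rho}v .
\end{equation}
It is nondecreasing in $\rho$ and does not depend on the additive constant in $\varphi_T$.

Until the end of Proposition \ref{step}, we assume that $K^2\rho\leq c_0R$ and that
\begin{equation}\label{hyp}
\mathcal E(K^2\rho)\leq e:=(K^2\rho)^\beta .
\end{equation}
We normalize $\varphi_T$ so that $w\leq0$ and $v\geq-e$ on $B_{K^2\rho}$. The symbol $o(1)$ denotes a quantity that tends to zero as $\rho\to\infty$, uniformly in $T$. By the choice of $\beta$,
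\begin{equation}\label{small}
e\rho^{-2}=o(1),\qquad\rho^{2-\epsilon/2n}=o(1)\,e .
\end{equation}

We first show that the two metrics are close in $L^1$ where $v$ is negative. Let $\xi_1,\ldots,\xi_n$ be the eigenvalues of $\omega_0$ with respect to $\omega_T$.

\begin{lemma}\label{close}
We have $\int_{B_{K\rho}\cap\{v<0\}}\sum_j|\xi_j-1|\,d\mu=o(1)\,\mu(B_\rho)$.
\end{lemma}

\begin{proof}
Put $\zeta=\zeta_{K\rho}$ and $\omega'=\hat\omega_T-e\,dd^c\zeta$, so that $\omega_T=\omega'+dd^c(v+e\zeta)$. By \eqref{cut}, \eqref{small} and Proposition \ref{ref}(1), on $N_{T_1}$ we have $\omega'\geq\frac a2\omega_0$, and $\omega'\geq(1-o(1))\omega_0$ almost everywhere outside $Z$.

The set $U=\{\zeta<1,\ v+e\zeta<0\}$ is $G$-invariant and contains $B_{K\rho}\cap\{v<0\}$. On its boundary $v+e\zeta\geq0$. The comparison principle gives
\begin{equation}\label{comp}
\int_U(\tr_{\omega_T}\omega'-n)\,\omega_T^n\leq0 .
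\end{equation}
Let $\mathcal D=\sum_j(\xi_j-1-\log\xi_j)\geq0$. By \eqref{almost}, $\sum_j\xi_j=n+\mathcal D+o(1)$. So the integrand in \eqref{comp} is at least $\frac a2\mathcal D-o(1)-n\one_Z$. Proposition \ref{ref}(2) now gives $\int_U\mathcal D\,d\mu=o(1)\mu(B_\rho)$. We conclude by using $\sum_j|\xi_j-1|\leq C(\mathcal D^{1/2}+\mathcal D)$.
\end{proof}

Put $\tilde w=\max(w,-e)$. On $B_{K^2\rho}$ it takes values in $[-e,0]$, equals $v$ outside $Z$, and satisfies $\Delta_0\tilde w\geq-C\rho^{-\epsilon}$.

\begin{lemma}\label{approx}
There is a harmonic function $h$ on $B_\rho$ with $-e\leq h\leq0$ and
\begin{equation}
\fint_{B_\rho}|\tilde w-h|\,d\mu=o(1)\,e .
\end{equation}
\end{lemma}

\begin{proof}
Put $u=(-v)_+$ and $\chi=1-\zeta_\rho$. On the support of $\chi$, Kato's inequality, Proposition \ref{ref}(1) and \eqref{almost} give
\begin{equation}
\Delta_{\omega_T}u\geq\one_{\{v<0\}}(\tr_{\omega_T}\hat\omega_T-n)\geq-C\rho^{-\epsilon}-n\one_Z .
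\end{equation}
Integrating against $\chi$ on $M$, we obtain
\begin{equation}\label{super}
\int u\,\Delta_{\omega_T}\chi\;\omega_T^n\geq-C\rho^{-\epsilon}\mu(B_\rho).
\end{equation}
We have $0\leq u\leq e$, and $u$ vanishes where $v\geq0$. Also $|\Delta_{\omega_T}\chi-\Delta_0\chi|\leq C\rho^{-2}\sum_j|\xi_j-1|$. By Lemma \ref{close} and \eqref{almost}, replacing $\omega_T$ by $\omega_0$ in \eqref{super} changes the left side by $o(1)\,e\rho^{-2}\mu(B_\rho)$. Since $u=-\tilde w$ outside $Z$, replacing $u$ by $-\tilde w$ causes an error of the same size. Using \eqref{small}, we find
\begin{equation}
\int\tilde w\,\Delta_0\chi\,d\mu\leq o(1)\,e\rho^{-2}\mu(B_\rho).
\end{equation}
Together with $\Delta_0\tilde w\geq-C\rho^{-\epsilon}$, this shows that the measure $\Delta_0\tilde w$ has total variation $o(1)\,e\rho^{-2}\mu(B_\rho)$ on $B_\rho$.

Let $h$ be the harmonic function with $\tilde w-h\in W_0^{1,2}(B_\rho)$. Let $g\in W_0^{1,2}(B_\rho)$ solve $\Delta_0g=\operatorname{sign}(\tilde w-h)$. Then $\int|\tilde w-h|\,d\mu=\int g\,\Delta_0\tilde w\,d\mu$, and $|g|\leq C\rho^2$ by \eqref{tors}. The lemma follows.
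\end{proof}

\begin{proposition}\label{step}
There are $\theta\in(0,1)$ and $\rho_1$, independent of $T$, such that \eqref{hyp} implies $\mathcal E(\theta\rho)\leq(\theta\rho)^\beta$ whenever $\rho\geq\rho_1$.
\end{proposition}

\begin{proof}
Let $\theta$ be small. In this proof $o(1)$ may depend on $\theta$, but the constants $C$ and $C_1$ do not. Let $h_0$ be the value of $h$ at the center of $B_\rho$. By Proposition \ref{harm}, for large $\rho$,
\begin{equation}
|h-h_0|\leq C_1\theta^2e\qquad\text{on }B_{K\theta\rho}.
\end{equation}
Apply \eqref{MV} to $\tilde w-h_0$. Lemma \ref{approx} gives
\begin{equation}\label{upper}
\sup_{B_{\theta\rho}}w\leq h_0+C\theta^2e+o(1)\,e .
\end{equation}

For the lower bound put $h_1=h_0-2C_1\theta^2e\leq0$. A point of $B_{K\theta\rho}$ where $v<h_1$ either lies in $Z$ or satisfies $|\tilde w-h|>C_1\theta^2e$. Hence
\begin{equation}\label{few}
\mu(\{v<h_1\}\cap B_{K\theta\rho})=o(1)\,\mu(B_{K\theta\rho}).
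\end{equation}
Put $\zeta=\zeta_{\theta\rho}$, $\omega'=\hat\omega_T-e\,dd^c\zeta$ and $u=h_1-v-e\zeta$. On $B_{K\theta\rho}$ we have $u\leq0$ wherever $\zeta=1$. For large $\rho$ we also have there
\begin{equation}
\omega'\geq\frac a2\omega_0,\qquad\omega_T^n-(\omega')^n\leq H\mu,\qquad H=C\bigl(e(\theta\rho)^{-2}+\rho^{-\epsilon}+\one_Z\bigr).
\end{equation}
For $L\geq0$, the restriction of $(u-L)_+$ to $\{\zeta<1\}$ extends by zero to a continuous function with compact support on $M$. Integrating by parts as in \eqref{energy}, with $\omega'$ in place of $\hat\omega_T$, we get
\begin{equation}
\int_{B_{K\theta\rho}}|d(u-L)_+|^2_{\omega_0}\,d\mu\leq C\int_{B_{K\theta\rho}}H(u-L)_+\,d\mu .
\end{equation}
By Proposition \ref{ref}(2) and \eqref{small}, we have $(\theta\rho)^2(\fint_{B_{K\theta\rho}}H^{2n})^{1/2n}\leq Ce$. So Lemma \ref{DG} and \eqref{few} give $u\leq o(1)\,e$. Since $\zeta=0$ on $B_{\theta\rho}$,
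\begin{equation}\label{lower}
\inf_{B_{\theta\rho}}v\geq h_0-2C_1\theta^2e-o(1)\,e .
\end{equation}

By \eqref{upper} and \eqref{lower}, $\mathcal E(\theta\rho)\leq(C\theta^2+o(1))K^{2\beta}\rho^\beta$. As $\beta<2$, we can fix $\theta$ with $C\theta^2K^{2\beta}\leq\theta^\beta/2$. We then take $\rho_1$ large.
\end{proof}

Proposition \ref{outer} gives $\mathcal E(c_0R)\leq(c_0R)^\beta$ for large $T$. Applying Proposition \ref{step} repeatedly, and using the monotonicity of $\mathcal E$, we obtain a constant $\rho_0$ independent of $T$ such that
\begin{equation}\label{allscales}
\mathcal E(\rho)\leq C\rho^\beta\qquad\text{for }\rho_0\leq\rho\leq c_0R .
\end{equation}
We may assume that $B_{\rho_0}\not\subset Z$. From now on we normalize $\varphi_T$ by $\sup_{B_{\rho_0}}w=0$.

\begin{theorem}\label{apriori}
With constants independent of $T$,
\begin{align}
w&\leq C\rho^\beta&&\text{on }B_\rho,\ \rho_0\leq\rho\leq c_0R,\label{A1}\\
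\varphi_T&\geq c\,\tau\min(\tau,T)^{p-1}-C&&\text{on }M,\label{A2}\\
\varphi_T&\leq C(1+\tau^p)&&\text{on }\{\tau\leq cT\}.\label{A3}
\end{align}
\end{theorem}

\begin{proof}
At a point of $B_{\rho_0}\setminus Z$ we have $v=w\leq0$. So \eqref{allscales} gives \eqref{A1}. It also gives $v\geq-C\rho^\beta$ on $B_\rho$, and Proposition \ref{outer} gives $v\geq-CR^\beta$ everywhere. Thus $v\geq-C(1+\min(\tau,T))^{p\beta/2}$. Since $p\beta/2<p$, Proposition \ref{ref}(4) implies \eqref{A2}.

By \eqref{A1}, $\varphi_T=w+\varphi_0-\gamma\leq C(1+\tau^p)-\gamma$ on a set $\{\tau\leq c'T\}$. Given $x$ with $\tau(x)\leq c'T-1$, take a coordinate ball in $\oM$ centered at $x$, of radius $ce^{-\tau(x)/2}$. On it $\tau\leq\tau(x)+1$, because $e^{-\tau/2}$ is Lipschitz. The average of $-\gamma$ over this ball is at most $C(1+\tau(x))$, because $\gamma$ has logarithmic poles. The sub-mean value inequality for the $\kappa$-plurisubharmonic function $\varphi_T$ now gives \eqref{A3}.
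\end{proof}

\section{Existence of the complete Ricci-flat metric}\label{s6}

It remains to let $T\to\infty$. Theorem \ref{apriori} gives smooth convergence on compact subsets of $M$, including near $E$. Completeness does not follow from local convergence, and it is here that we use the nonnegative Ricci curvature of the approximations on all of $\oM$. We finish by comparing the limit with the orbifold metric.

\subsection{Convergence and completeness}

Let $A\geq0$ bound the bisectional curvature of $\kappa$. Since $\Ric(\omega_T)\geq0$, the Chern--Lu inequality gives, on $M$,
\begin{equation}
\Delta_{\omega_T}\bigl(\log\tr_{\omega_T}\kappa-(A+1)\varphi_T\bigr)\geq\tr_{\omega_T}\kappa-n(A+1).
\end{equation}
The function in parentheses tends to $-\infty$ along $\oM\setminus M$, so it attains its maximum in $M$. By \eqref{A2} we conclude that $\tr_{\omega_T}\kappa\leq Ce^{(A+1)\varphi_T}$. Together with \eqref{A3} and \eqref{eqT}, this shows that $\omega_T$ is uniformly equivalent to $\kappa$ on each compact subset of $M$.

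By the Evans--Krylov and Schauder estimates, a subsequence of $\varphi_T$ converges smoothly on compact sets to a function $\varphi$. The limit
\begin{equation}
\omega=\kappa+dd^c\varphi
\end{equation}
is a K\"ahler metric in $\mathfrak c|_M$ with $\omega^n=\mu$. In particular it is Ricci-flat. Fix $x_0\in M$, and let $r$ be the $\omega$-distance from $x_0$.

\begin{proposition}\label{complete}
We have $\tau^p\leq C(1+r^2)$. In particular, $\omega$ is complete.
\end{proposition}

\begin{proof}
Fix $x\in M$ with $L=\tau(x)\geq1$, and let $T$ be large in terms of $L$. By \eqref{A2} there is a constant $C_2$ such that $u_1=\varphi_T+C_2$ satisfies $u_1\geq c\,\tau\min(\tau,T)^{p-1}\geq0$. Put
\begin{equation}
u_2=C_3L^{p-1}\tau-u_1-L^p .
\end{equation}
By \eqref{A3} we can fix $C_3\geq1$, independently of $x$ and $T$, so that $u_2(x)\geq L^p$. Where $\tau\leq L/C_3$ we have $u_2\leq0$. Elsewhere $L^{p-1}\tau\leq Cu_1$. Hence $(u_2)_+\leq Cu_1$ everywhere.

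Since $\kappa$ and $\alpha$ are semipositive, $\Delta_{\omega_T}u_1\leq n$ and $\Delta_{\omega_T}u_2\geq-n$ on $M$. Along $\oM\setminus M$ the function $u_1$ tends to $+\infty$. The function $u_2$ tends to $-\infty$ there, because $t>C_3L^{p-1}$. So $u_1$ and $(u_2)_+$ satisfy the same inequalities weakly on $\oM$.

Let $r_T=1+\dist_{\omega_T}(x_0,x)$. Apply \eqref{MV} and \eqref{WH} on $(\oM,\omega_T)$:
\begin{equation}
L^p\leq u_2(x)\leq C\Bigl(\fint_{B(x_0,2r_T)}u_1\,\omega_T^n+r_T^2\Bigr)\leq C\bigl(u_1(x_0)+r_T^2\bigr)\leq Cr_T^2 .
\end{equation}
Along the subsequence, $\limsup r_T\leq1+r(x)$. This proves the estimate, and completeness follows because $\tau$ is proper.
\end{proof}

\subsection{Geometry at infinity}

Let $\nu_1,\ldots,\nu_n$ be the eigenvalues of $\omega$ with respect to $\omega_0$ on $M\setminus E$. Their product is one.

\begin{proposition}\label{asym}
For large $\rho$,
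\begin{equation}
\fint_{B_\rho}\sum_j\bigl(|\nu_j-1|+|\log\nu_j|\bigr)\,d\mu\leq C\rho^{(\beta-2)/2}.
\end{equation}
\end{proposition}

\begin{proof}
The function $w=\varphi+\gamma-\varphi_0$ is $\omega_0$-plurisubharmonic on $N$. Outside the non-free locus it satisfies
\begin{equation}
\Delta_0w=\sum_j(\nu_j-1-\log\nu_j)=:\mathcal D\geq0 .
\end{equation}
So it is subharmonic on $N$, and $\Delta_0w\geq\mathcal D$ in the sense of measures. By \eqref{A1}, $w\leq C\rho^\beta$ on $B_\rho$ for all large $\rho$, and $w$ is finite at some fixed point. Applying \eqref{WH} to $C'\rho^\beta-w$ gives $\fint_{B_\rho}|w|\,d\mu\leq C\rho^\beta$.

Testing $\Delta_0w$ against $1-\zeta_\rho$, we find $\fint_{B_\rho}\mathcal D\,d\mu\leq C\rho^{\beta-2}$. The integrand in the proposition is at most $C(\mathcal D^{1/2}+\mathcal D)$.
\end{proof}

\begin{proposition}\label{growth}
For large $\rho$, the ball $\{r<\rho\}$ has volume comparable to $\rho^{2k/p}$.
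\end{proposition}

\begin{proof}
By Proposition \ref{complete} the ball lies in $M_{C\rho^{2/p}}$, which gives the upper bound.

For the lower bound, regard $r$ as a function on $N$. It satisfies $|dr|^2_{\omega_0}\leq C\sum_j\nu_j$, so $\fint_{B_\rho}|dr|_{\omega_0}^2\,d\mu\leq C$ by Proposition \ref{asym}. By the Poincar\'e inequality, the averages of $r$ over $B_\rho$ and $B_{\rho/2}$ differ by at most $C\rho$. Summing over dyadic radii gives $\fint_{B_\rho}r\,d\mu\leq C\rho$. Hence $r\leq2C\rho$ on at least half of $B_\rho$.
\end{proof}

Propositions \ref{complete}, \ref{asym} and \ref{growth} complete the proof of Theorem \ref{general}, with $\delta=1-\beta/2$.

\section{The hyper-K\"ahler structure}\label{s7}

We return to the setting of Theorem \ref{main}. On a compact Ricci-flat manifold every holomorphic form is parallel. Here this conclusion requires control at infinity, which Proposition \ref{asym} supplies. The same proposition also allows us to determine the holonomy.

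Let $d=2$, let $\Gamma$ be trivial, and let $G=\mathfrak S_k$ with $k\geq2$. This group is admissible. The Hilbert--Chow morphism $\oM=\oS^{[k]}\to\oY$ is a crepant resolution \cite{Fog,Bea}, and $M=S^{[k]}$.

Let $\sigma_S$ be the given two-form on $S$. Choose $\mu_S$, a multiple of $\sigma_S\wedge\bar\sigma_S$, so that the Tian--Yau metric $\omega_S$ and the form $\sigma_S$ define a hyper-K\"ahler structure. On $M\setminus E$ we have $\sigma=\sum_i\sigma_i$, where $\sigma_i$ is the pullback of $\sigma_S$ from the $i$-th factor. Let $\omega$ be the metric given by Theorem \ref{general} for $E=bE_0$.

\begin{proposition}\label{HK}
The form $\sigma$ is parallel for $\omega$, and $(\omega,\sigma)$ is a hyper-K\"ahler structure.
\end{proposition}

\begin{proof}
At each point we can write $\sigma=\sum_{j=1}^ka_j\,e^{2j-1}\wedge e^{2j}$ in an $\omega$-unitary coframe, with $a_j>0$. We normalize the coframe and the norm so that $|\sigma|^2=\sum_ja_j^2$, and so that the corresponding coefficients for $\omega_0$ all equal one. The two metrics have the same volume form, so $\prod_ja_j=1$. Hence $|\sigma|_\omega^2\geq k$, with equality exactly when all $a_j=1$. On the other hand, $|\sigma|^2_\omega\leq k\max_j\nu_j^{-2}$. Thus the function $u=\log(|\sigma|_\omega^2/k)$ satisfies
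\begin{equation}
0\leq u\leq2\sum_j|\log\nu_j| .
\end{equation}

Since $\omega$ is Ricci-flat and $\sigma$ is holomorphic, $u$ is subharmonic on $(M,\omega)$. The ball $\{r<2\rho\}$ lies in the image of $B_{C\rho}$ and has comparable volume, by Propositions \ref{complete} and \ref{growth}. So \eqref{MV} and Proposition \ref{asym} give
\begin{equation}
\sup_{\{r<\rho\}}u\leq C\fint_{B_{C\rho}}u\,d\mu\leq C\rho^{(\beta-2)/2}.
\end{equation}
Letting $\rho\to\infty$, we obtain $u=0$. Hence all $a_j$ equal one. As $|\sigma|_\omega$ is constant, the Bochner formula gives $\nabla\sigma=0$.
\end{proof}

\begin{proposition}\label{hol}
Every parallel holomorphic two-form on $(M,\omega)$ is a multiple of $\sigma$. If $\oS$ contains a $(-1)$-curve, the holonomy group is $\mathrm{Sp}(k)$.
\end{proposition}

\begin{proof}
Let $\sigma'$ be such a form. By Hartogs' theorem it defines an invariant holomorphic two-form on $N$. The function $\log_+|\sigma'|_{\omega_0}$ is subharmonic on $N$ and is at most $C+\sum_j|\log\nu_j|$. By Proposition \ref{asym} and \eqref{MV}, it is bounded.

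The function $|\sigma'|^2_{\omega_0}$ is then bounded, and it is subharmonic in each variable separately. The surface $S$ has subquadratic volume growth, so it is parabolic \cite{CY}. Therefore $|\sigma'|_{\omega_0}$ is constant, and $\sigma'$ is parallel for $\omega_0$.

The Euler characteristic of $S$ equals that of $\oS$, which is at least three. So $S$ is not flat, and its holonomy is $\mathrm{SU}(2)$. The parallel holomorphic two-forms on $N$ are therefore spanned by $\sigma_1,\ldots,\sigma_k$. The invariant ones are the multiples of $\sigma$.

Since $\oS$ is simply connected, $H_1(S,\mathbb Z)$ is generated by a small loop around $D_S$. A $(-1)$-curve meets $D_S$ once and transversally, so its presence forces $H_1(S,\mathbb Z)=0$. As $\pi_1(S^{[k]})\cong H_1(S,\mathbb Z)$ \cite{Bea}, the manifold $M$ is then simply connected. Each factor in its de Rham decomposition is hyper-K\"ahler and contributes a parallel holomorphic two-form, and flat $\mathbb H^k$ has more than one such form. So $M$ is irreducible. By Berger's classification its holonomy is $\mathrm{Sp}(k)$.
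\end{proof}

We have $p=3/2$ for a weak del Pezzo surface and $p=2$ for a rational elliptic surface. The volume growth exponent $2k/p$ in Theorem \ref{general} is therefore $4k/3$ or $k$. Together with Propositions \ref{HK} and \ref{hol}, this proves Theorem \ref{main}.

\end{document}
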